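# On the complexity of algebraic numbers in short ranges of lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(m)$ be the number of blocks of length $m$ in the base-$b$ expansion of a real algebraic number of degree $d\ge2$. We prove that every interval $[n,\,n(\log n)^{d+2}]$ with $n$ large contains a length $m$ with $p(m)\gg m\log m/(\log\log m)^2$. We also prove that $p(n)\gg n(\log n/\log\log n)^{1/2}$ at each individual length $n$, unless a long periodic block occurs early in the expansion. All constants are effective. The proof does not use the Subspace Theorem.

## 1. Introduction

Fix an integer $b\ge 2$. Borel [5] predicted that the base-$b$ digits of an irrational algebraic number behave like those of a random number. In particular, the number $p(n)$ of distinct blocks of $n$ consecutive digits should be $b^n$. Irrationality alone gives $p(n)\ge n+1$, and Ferenczi and Mauduit [11] showed that $p(n)-n\to\infty$. Adamczewski and Bugeaud [1], using a criterion obtained with Luca [2] from the Subspace Theorem, proved that
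$$\lim_{n\to\infty}\frac{p(n)}{n}=+\infty. \tag{1}$$

The first rate is due to Bugeaud and Evertse [7]. They showed that
$$\limsup_{n\to\infty}\frac{p(n)}{n(\log n)^{\eta}}=+\infty \tag{2}$$
for every $\eta<1/11$. Stephan extended (2) to $\eta<1/4$ in [17] and to $\eta<1/2$ in [18], where he explains why $1/2$ is the limit of that approach. These proofs take one repetition from each of many widely spaced scales and apply the Quantitative Subspace Theorem. They therefore locate a length of large complexity only within a long range.

We show that (2) holds for every $\eta<1$, and that a suitable length lies within a factor $(\log n)^{O(1)}$ of any prescribed $n$. Under a hypothesis on periodic blocks, we obtain a bound at the prescribed length itself.

The method is as follows. A prefix of low complexity is a product of few distinct words. We regard their values, and the powers of $b$ given by their lengths, as the coordinates of a rational point $x$. The minimal polynomial of our number produces a polynomial relation with small coefficients at $x$. We differentiate it along integer vectors of controlled size. One long repetition then shows that a rational number with a very large denominator is a critical value of a small polynomial, which is impossible.

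Several ingredients have predecessors. The construction of the relation is in the spirit of the methods of Runge and Mahler, and of the gap argument of Bailey, Borwein, Crandall and Pomerance [4]. For automatic numbers, a proof by Mahler's method is given by Adamczewski and Faverjon [3]. Differentiating an approximation is classical over function fields, see Kolchin [15]. Our main new tool is the bound for the size of the vectors (Proposition B).

Throughout, $\xi=\sum_{k\ge1}a_kb^{-k}$, with $a_k\in\{0,\dots,b-1\}$, is algebraic of degree $d\ge2$. The constants $c$, $C$, $n_0$ and those implied by $\ll$ are positive and effectively computable from $\xi$ and $b$. The block of length $m$ *at position* $k\ge0$ is $a_{k+1}\dots a_{k+m}$. We write $p(m,X)$ for the number of distinct blocks of length $m$ at positions $k<X$. This is non-decreasing in $m$. The position $k$ is *new for the length* $m$ if its block of length $m$ occurs at no smaller position.

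The results are stated in Section 2. Section 3 contains two propositions on polynomial relations. Section 4 derives from them a combinatorial criterion, which is applied in Section 5. Section 6 describes what remains open.

## 2. Main results

**Theorem 1.** *For every $n\ge n_0$ there is an integer $m$ with $n\le m\le n(\log n)^{d+2}$ such that*
$$p(m)\ge c\,\frac{m\log m}{(\log\log m)^2}.$$
*This many blocks of length $m$ occur already among the first $n(\log n)^{d+2}$ digits.*

The interval in Theorem 1 contains only $O(\log\log n)$ dyadic scales. The next result concerns a single length.

**Theorem 2.** *Let $n\ge n_0$. Assume that, among the first $n^2$ digits of $\xi$, no block of length at least $n/4$ has a period at most $n/\log n$. Then*
$$p(n)\ge c\,n\Big(\frac{\log n}{\log\log n}\Big)^{1/2}.$$

One may also measure complexity at the scale $n$ by the number of words needed to build the expansion, as in the notion of rank studied by Ferenczi [10]. For this measure no hypothesis is needed.

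**Theorem 3.** *Let $n\ge n_0$. If $a_1\dots a_{n^2}$ is a prefix of a product of words taken from a set of $r$ words, all of length between $n$ and $2n$, then $r\ge c(\log n/\log\log n)^{1/2}$.*

## 3. Polynomial relations at a point

Let $s\ge2$, and let $\ell_1,\dots,\ell_s$ be integers with $1\le\ell_i\le n$ and $\ell_1=n$. Let $w_i\in[0,1]$ satisfy $b^{\ell_i}w_i\in\mathbf Z$, and put
$$x=(b^{-\ell_1},\dots,b^{-\ell_s},w_1,\dots,w_s).$$
We work in $\mathbf Z[X_1^{\pm1},\dots,X_s^{\pm1},Y_1,\dots,Y_s]$ and call its elements polynomials. The *weight* of the monomial $X^\nu Y^\mu$ is $\sum\nu_i\ell_i$. We write $\|P\|$ for the sum of the absolute values of the coefficients of $P$. We say that $P$ has *size at most* $B$ if $\|P\|\le e^B$ and all its exponents have absolute value at most $B$. A *relation* is a polynomial vanishing at $x$.

Taylor expansions at $x$ are taken in the coordinates $y_1,\dots,y_{2s}$ defined by
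$$X_i=b^{-\ell_i}(1+y_i),\qquad Y_i=w_i+y_{s+i}.$$
Let $\mathcal L$ be the space of rational linear forms in the $y_i$. If $\phi$ is a rational function over $\mathbf Q$, regular at $x$, then $\nabla\phi\in\mathcal L$ denotes the linear part of its expansion. The value of this form at $v\in\mathbf Z^{2s}$ is denoted by $\partial_v\phi$. Let $\mathcal N(B)\subset\mathcal L$ be the span of the forms $\nabla Q$, where $Q$ runs over the relations of size at most $B$.

We shall twice use the following fact, valid for integers $q\ge 2$ and $c_j$:
$$\text{if }\sum_{j=0}^{J} c_jq^{-j}=0\text{ and all }|c_j|<q,\text{ then all }c_j=0. \tag{3}$$
Indeed, the last non-zero $c_j$ would be divisible by $q$.

The first proposition is a form of the arithmetic Bézout inequality (compare [16]). We prove it by means of an algebraic dependence, as in Jelonek [12].

**Proposition A.** *Let $B\ge s$. Let $\phi=P_1/P_2$, where $P_1,P_2$ have size at most $B$ and $P_2(x)\ne0$. If $\nabla\phi\in\mathcal N(B)$, then the denominator of $\phi(x)$ is at most $\exp(B^{c_0s})$, where $c_0$ is an effective absolute constant.*

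*Proof.* Choose at most $2s$ relations $Q_i$ of size at most $B$ such that $\nabla\phi$ is a combination of the $\nabla Q_i$. Multiply the $Q_i$ and the pair $(P_1,P_2)$ by monomials to remove negative exponents. With new variables $Z$ and $\Lambda_i$, put
$$G=Z+\Lambda_0(P_1-ZP_2)+\sum_{i\ge1}\Lambda_iQ_i .$$
This polynomial has a critical point above $x$ with $Z=\phi(x)$ and $\Lambda_0=1/P_2(x)$. Its value there is $\gamma=\phi(x)$. The number of variables is $m\le4s+2$, and there is an integer $\delta=B^{O(1)}$ bounding $m$, $\deg G$ and $\log\|G\|$.

Let $V\subset\mathbf C^m$ be an irreducible component of the critical set through this point, and let $k$ be its codimension. Then $G=\gamma$ on $V$.

There are combinations $g_1,\dots,g_k$ of the partial derivatives of $G$, with integer coefficients in $[0,\delta^m]$, such that $V$ is a component of $\{g_1=\dots=g_k=0\}$. To see this, suppose that $j<k$ and that all components of $\{g_1=\dots=g_j=0\}$ containing $V$ have codimension $j$. There are at most $\delta^m$ of them, by Bézout's inequality, and none lies in the critical set. So the coefficient vector of $g_{j+1}$ has only to avoid $\delta^m$ proper subspaces, which is possible in the given range.

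Choose a smooth point $y$ of $V$ lying on no other component of $\{g_1=\dots=g_k=0\}$. We may require that some $m-k$ of the variables, denoted by $u$, be local coordinates on $V$ at $y$, and that their values $u(y)$ be algebraically independent over $\mathbf Q$. Then $y$ is isolated in its fibre for the map $(g,u):\mathbf C^m\to\mathbf C^m$. Hence this map is open at $y$.

We seek a non-zero integer polynomial $\Phi$, of degree less than $D$ in each of its $m+1$ variables, such that $\Phi(g,u,G)=0$. There are $D^{m+1}$ unknowns and at most $((m+1)\delta D)^m$ equations. For $D=2((m+1)\delta)^m$, Siegel's lemma gives a solution with $\log\|\Phi\|\le\delta^{O(m)}$.

Let $\Phi_0$ be the part of $\Phi$ of lowest degree in the first $k$ variables, and let $a\in\mathbf C^k$. As $\varepsilon\to0$, there are points tending to $y$ at which $(g,u)=(\varepsilon a,u(y))$. In the limit we get $\Phi_0(a,u(y),\gamma)=0$. Since $a$ is arbitrary and $\gamma$ is rational, $\Phi_0(\cdot,\cdot,\gamma)$ vanishes identically. So $\gamma$ is a root of a non-zero integer polynomial whose coefficients are bounded by $\|\Phi\|$. $\square$

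The gradient of a relation of size $B$ may have logarithmic height of order $Bn$. The next proposition gives vectors annihilating such gradients, with a bound that does not depend on $B$. Its proof uses the idea of Kempf's optimal filtration [13]. Averages of weights over spaces of polynomials play a related role in [9] and [8].

**Proposition B.** *Let $B\ge\max(1000,ds)$ be an integer and let $n\ge B^6$. There is a set $\mathcal T\subset\mathbf Z^{2s}$, possibly empty, with the following properties.*

(a) *Every $v\in\mathcal T$ has coordinates bounded in absolute value by $b^{(20ds+7)n}$.*

(b) *We have $\partial_vQ=0$ for every $v\in\mathcal T$ and every relation $Q$ of size at most $B$ and of total degree at most $d$ in $Y$.*

(c) *Every form in $\mathcal L$ which vanishes on $\mathcal T$ belongs to $\mathcal N(B^5)$.*

*Proof.* Put
$$L=10ds,\quad S=20sB,\quad U=3^{S^2},\quad \kappa=(2s+2)S,\quad R=S^{s-1}\binom{L+s}{s}.$$
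Let $\mathcal M(T)$ be the set of monomials $X^\nu Y^\mu$ of weight in $[0,Tn)$ such that $|\mu|\le L$ and $0\le\nu_i<S$ for $2\le i\le s$. Since $\ell_1=n$, it has $TR$ elements. A polynomial supported on $\mathcal M(S)$ becomes an ordinary polynomial of degree at most $\kappa$ when multiplied by $X_1^{sS}$. It is therefore determined by its Taylor coefficients of degree at most $\kappa$. Our hypotheses give
$$SRU\kappa^{\kappa}\le \exp(B^5),\qquad SRU\,\big(8s\,2^{4s^2}\big)^{\kappa}<b^n. \tag{4}$$

Let $\mathbf e=(e_1,\dots,e_{2s})$ be a basis of $\mathcal L$. Write $c_\alpha(P)$ for the coefficient of $\mathbf e^\alpha$ in the Taylor expansion of $P$. By an *order* we mean a total order $\prec$ on the exponents $\alpha$ with $|\alpha|\le\kappa$, in which smaller degrees come first. For a random polynomial $P$ taking finitely many values, put
$$h_\alpha(P)=\mathbf H\big(c_\alpha(P)\mid c_\gamma(P),\ \gamma\prec\alpha\big),$$
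where $\mathbf H$ is Shannon entropy. We use three facts.

(E1) We have $\sum_\alpha h_\alpha(P)\le\mathbf H(P)$, with equality if $P$ is supported on $\mathcal M(S)$. This is the chain rule.

(E2) If $P'$ is independent of $P$, then $h_\alpha(P+P')\ge h_\alpha(P)$. This follows by conditioning on $P'$.

(E3) If $h_\alpha(P)>0$, then $c_\alpha$ is the first non-zero coefficient of the difference of two values of $P$.

From now on, $P$ is supported on $\mathcal M(S)$ and has independent coefficients, uniform in $\{0,\dots,U-1\}$. Thus $\mathbf H(P)=SR\log U$. Put
$$\beta=\beta(\mathbf e,\prec)=\frac1{\mathbf H(P)}\sum_\alpha h_\alpha(P)\,\alpha\ \in\ \mathbf R_{\ge0}^{2s}.$$

*Step 1: choice of a filtration.* A basis $\mathbf e$ and a vector $\lambda\in\mathbf R^{2s}$ define a filtration $\mathcal L^t=\operatorname{span}\{e_i:\lambda_i\ge t\}$. Call an order $\lambda$-*compatible* if, within each degree, smaller values of $\lambda\cdot\alpha$ come first. For every order, every $k\le\kappa$ and every real $t$, the chain rule gives
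$$\sum_{|\alpha|=k,\ \lambda\cdot\alpha\le t}h_\alpha(P)\ \le\ \mathbf H\big((c_\alpha)_{|\alpha|=k,\ \lambda\cdot\alpha\le t}\ \big|\ (c_\gamma)_{|\gamma|<k}\big).$$
Equality holds if the order is $\lambda$-compatible, and also if $t$ is large. The right side depends only on the filtration, because the span of the $\mathbf e^\alpha$ with $|\alpha|=k$ and $\lambda\cdot\alpha>t$ does. Hence the $\lambda$-compatible orders minimize $\lambda\cdot\beta(\mathbf e,\prec)$, and the minimum depends only on the filtration.

Let $\Delta(\mathbf e)$ be the convex hull of the vectors $\beta(\mathbf e,\prec)$. The probability space has finitely many partitions, so only finitely many such polytopes occur. Choose $\mathbf e$ with $\Delta(\mathbf e)$ as far as possible from the origin, and let $\lambda$ be the point of $\Delta(\mathbf e)$ nearest to the origin. Then $\lambda_i\ge0$ for all $i$, and the minimum of $\lambda\cdot\beta$ on $\Delta(\mathbf e)$ is $|\lambda|^2$.

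We fix the resulting filtration. A basis is *adapted* if, together with $\lambda$, it defines this filtration. We claim:

$(*)$ *For every adapted basis $\mathbf e'$ and every $\theta\in\mathbf R^{2s}$, some $\lambda$-compatible order satisfies $\theta\cdot\beta(\mathbf e',\prec)\le\theta\cdot\lambda$.*

Indeed, the minimum of $\lambda\cdot\beta$ on $\Delta(\mathbf e')$ is again $|\lambda|^2$, and $\Delta(\mathbf e')$ contains a point of norm at most $|\lambda|$. That point must be $\lambda$. For small $\varepsilon>0$, a $(\lambda+\varepsilon\theta)$-compatible order is $\lambda$-compatible. It satisfies $\lambda\cdot\beta=|\lambda|^2$ and $(\lambda+\varepsilon\theta)\cdot\beta\le(\lambda+\varepsilon\theta)\cdot\lambda$. This proves $(*)$.

*Step 2: if $Q$ is as in* (b), *then $\nabla Q\in\mathcal L^{1/2}$.* We may assume $\nabla Q\ne0$. Choose an adapted basis with $e_i=\nabla Q$ for some $i$, and take any order.

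Let $P'$ be independent of $P$, with independent coefficients uniform in $\{0,\dots,3^{-B}U-1\}$. We let it be supported on the monomials of weight in $[sBn,(S-sB)n)$ such that $|\mu|\le L-d$ and $B\le\nu_j<S-B$ for $j\ge2$. Then $QP'$ is supported on $\mathcal M(S)$, and its coefficients have absolute value less than $U$. Hence
$$\mathbf H(P+QP')\le SR\log(3U)\le 1.1\,\mathbf H(P).$$
Also
$$\frac{\mathbf H(QP')}{\mathbf H(P)}=\frac{\mathbf H(P')}{\mathbf H(P)}\ge\Big(1-\frac{2sB}S\Big)^2\Big(1-\frac{ds}L\Big)\Big(1-\frac B{S^2}\Big)\ge0.6 .$$

The lowest homogeneous part of a non-zero multiple of $Q$ is divisible by $e_i$. By (E3), $h_\alpha(QP')=0$ whenever $\alpha_i=0$. Now (E1) and (E2) give
$$\sum_{\alpha_i=0}h_\alpha(P)+\mathbf H(QP')\le\mathbf H(P+QP').$$
Thus $\beta_i\ge1/2$ for every order. Taking for $\theta$ the $i$-th unit vector in $(*)$, we get $\lambda_i\ge1/2$.

*Step 3: $\mathcal L^t\subset\mathcal N(B^5)$ for $t>0$.* Choose an adapted basis, part of which spans $\mathcal N(B^5)$. Let $P_0$ be a non-zero difference of two values of $P$. Let $\psi$ be its lowest homogeneous part, and suppose that it has degree $k\ge1$.

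Apply to $P_0$ any $k-1$ of the operators $X_j\,\partial/\partial X_j$ and $\partial/\partial Y_j$, repetitions allowed. By (4), the result is a relation of size at most $B^5$. Its gradient is the corresponding partial derivative of $\psi$. So all derivatives of $\psi$ of order $k-1$ lie in $\mathcal N(B^5)$, and $\psi$ involves no $e_i$ outside this space.

For such an $e_i$, (E3) gives $\beta_i=0$ for every order. Taking for $\theta$ the opposite of the $i$-th unit vector in $(*)$, we get $\lambda_i=0$.

*Step 4: heights.* Identify $\mathcal L$ with $\mathbf Q^{2s}$, with its Euclidean norm and its lattice $\Lambda=\mathbf Z^{2s}$. By Hermite's reduction theorem, a lattice of rank $k$ has a basis whose lengths have product at most $2^{k^2}$ times the covolume.

For each jump $t$ of the filtration, project $\Lambda\cap\mathcal L^t$ to the orthogonal complement of $\mathcal L^{>t}$. Choose such a basis $(\hat e_i)$ of the projection, and lift it to vectors $e_i\in\Lambda\cap\mathcal L^t$. Together, the $e_i$ form an adapted $\mathbf Z$-basis of $\Lambda$. Put $\sigma_i=\log_b|\hat e_i|$. By Hadamard's inequality,
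$$0\le\log_b\operatorname{covol}(\Lambda\cap\mathcal L^t)\le\sum_{\lambda_i\ge t}\sigma_i. \tag{5}$$
The determinant of the unit vectors $\hat e_i/|\hat e_i|$ has absolute value at least $2^{-4s^2}$. So each $y_j$ is a combination of them with coefficients bounded by $2^{4s^2}$.

Fix a $\lambda$-compatible order. We shall prove that
$$\sigma\cdot\beta\le(L+3)n. \tag{6}$$

Let $P_0$ be a difference of two values of $P$ with $c_\gamma(P_0)=0$ for all $\gamma\prec\alpha$. Each $e_i-\hat e_i$ is a combination of vectors $\hat e_j$ with $\lambda_j>\lambda_i$. By compatibility, $c_\alpha(P_0)$ is therefore also the coefficient of $\hat{\mathbf e}^\alpha$ in the basis $\hat{\mathbf e}$. In the coordinates $y_j$, the Taylor coefficients of $P_0$ of degree $|\alpha|$ have absolute sum at most $SRU4^\kappa$. So (4) gives $|c_\alpha(P_0)|<b^{n-\sigma\cdot\alpha}$. Moreover, these Taylor coefficients lie in $b^{-(S+L)n}\mathbf Z$, and $\mathbf e$ is a $\mathbf Z$-basis. Putting $u_\alpha=S+L+1-\lfloor\sigma\cdot\alpha/n\rfloor$, we conclude that
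$$b^{(S+L)n}c_\alpha(P_0)\ \text{ is an integer of absolute value less than }\ b^{u_\alpha n}. \tag{7}$$
In particular, $u_\alpha\ge1$ if $h_\alpha(P)>0$.

Let $T$ be a multiple of $(2S)!$. With independent copies $P_{u,j}$ of $P$, put
$$P_u^*=\sum_{0\le j<T/u}X_1^{ju}P_{u,j},\qquad P^*=\sum_{u=1}^{2S}P_u^* .$$
The polynomial $P^*$ is supported on $\mathcal M(T+S)$, and its coefficients lie in $[0,2S^2U)$. Hence
$$\mathbf H(P^*)\le(T+S)R\log(2S^2U).$$

Suppose that $u=u_\alpha$ lies in $[1,2S]$. Condition on all the $c_\gamma(P_{u,j})$ with $\gamma\prec\alpha$. These determine the $c_\gamma(P_u^*)$ with $\gamma\prec\alpha$. If two outcomes agree on these data and on $c_\alpha(P_u^*)$, then the differences $P_j$ of their components satisfy
$$\sum_jb^{-jun}c_\alpha(P_j)=0 .$$
By (7) and (3), every $c_\alpha(P_j)$ is zero. So, under the conditioning, $c_\alpha(P^*_u)$ determines all the $c_\alpha(P_{u,j})$. With (E2), this gives
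$$h_\alpha(P^*)\ge h_\alpha(P_u^*)\ge \frac{T}{u_\alpha}\,h_\alpha(P).$$

We sum over $\alpha$ and let $T\to\infty$. We have $2-u/S\le S/u$ for $u>0$, and $2-u/S<0$ for $u>2S$. Therefore
$$\sum_\alpha h_\alpha(P)\Big(2-\frac{u_\alpha}S\Big)\le SR\log(2S^2U)\le\Big(1+\frac1S\Big)\mathbf H(P).$$
Thus the mean of $u_\alpha$ for the weights $h_\alpha(P)/\mathbf H(P)$ is at least $S-1$. Since $u_\alpha\le S+L+2-\sigma\cdot\alpha/n$, this proves (6).

*Conclusion.* By (6) and $(*)$ with $\theta=-\sigma$, we have $\sigma\cdot\lambda\le(L+3)n$. Integrating (5) over $t>0$, we find $t\in(0,1/2]$ such that $\Lambda\cap\mathcal L^t$ has covolume at most $b^{2(L+3)n}$. The lattice of integer vectors annihilated by $\mathcal L^t$ has the same covolume. Let $\mathcal T$ be a reduced basis of it. Each of its vectors has length at least $1$, hence at most $2^{4s^2}b^{2(L+3)n}$. This gives (a), while Steps 2 and 3 give (b) and (c). $\square$

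## 4. An effective criterion for words with few building blocks

**Theorem 4.** *There is an effectively computable integer $C=C(\xi,b)$ with the following property. Let $n,r,N$ be positive integers with $N\ge Cr^d$. Assume that*

(i) *the word $a_1\dots a_{Nn}$ is a product of at most $N^3$ words of length at most $n$, of which at most $r$ are distinct;*

(ii) $p(Crn,Nn)\le\sqrt N\,n$.

*Then $n\le N^{Cr}$.*

**Remark.** Condition (ii) serves only to find one repetition whose length exceeds $rn$ by a large constant factor. The criterion of [1, 2] requires infinitely many repetitions.

Throughout the proof, $C$ is sufficiently large in terms of $\xi$ and $b$. Put
$$s=r+9,\qquad H=20ds+8,\qquad m=5Hn,\qquad B=N^7 .$$
We may assume $n\ge B^6$, since otherwise there is nothing to prove. Let $\xi_k$ be the fractional part of $b^k\xi$. Call the position $k$ *nearly rational* if $|\xi_k-\rho_k|\le b^{-3Hn}$ for some rational number $\rho_k$ of denominator at most $b^{Hn}$.

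**Lemma 1.** *There are positions $k<k'$ with $k'+m\le Nn/2$, carrying the same block of length $m$, such that one of the following holds. Here $\rho$ is the number with purely periodic expansion $0.\overline{a_{k+1}\dots a_{k'}}$.*

(I) *The position $k'$ is not nearly rational.*

(II) *The denominator of $\rho$ is at most $b^{Hn}$.*

*Proof.* Put $\Theta=\lfloor\sqrt N\,n\rfloor$. Then $m\le\Theta$, and $p(2m,Nn)\le\Theta$ by (ii). Consider the intervals $[(2u+1)\Theta,(2u+2)\Theta]$ for the integers $0\le u\le\Theta/m$. They lie below $4\Theta^2/m\le Nn/4$.

If $j\ge m$ is new for the length $m$, then the $m$ positions in $(j-m,j]$ are new for the length $2m$. If each of our intervals contained such a $j$, we would get $p(2m,Nn)>\Theta$. So one of them, say $I$, contains no position which is new for the length $m$.

If some $k'\in I$ is not nearly rational, take for $k$ an earlier position of its block. Then (I) holds.

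Otherwise $\rho_j$ is defined for every $j\in I$. Distinct rationals of denominator at most $b^{Hn}$ differ by at least $b^{-2Hn}$. Hence $\rho_{j+1}=b\rho_j-a_{j+1}$ whenever $j,j+1\in I$. Two of the $\Theta+1$ positions in $I$, say $k<k'$, carry the same block of length $m$. For the same reason $\rho_k=\rho_{k'}$, and the recurrence then gives $\rho_k=\rho$. So (II) holds. $\square$

We fix $k$ and $k'$ as in Lemma 1. The word $a_{k+1}\dots a_{k'+m}$ has period $k'-k$, so
$$|\xi_k-\rho|\le b^{-m},\qquad|\xi_{k'}-\rho|\le b^{-m}. \tag{8}$$

Refine the factorization in (i) by cutting at the positions $k$, $k'$, $k+m$ and $k'+m$. This creates at most eight new words. After adding $W_1=0^n$, and unused words if necessary, we have a list $W_1,\dots,W_s$ of non-empty words of length at most $n$ such that
$$a_1\dots a_{Nn}=W_{i_1}\dots W_{i_T},\qquad T\le N^3+4 .$$
We use Section 3 with $\ell_i=|W_i|$ and with $w_i$ the number written $0.W_i$ in base $b$. For $0\le t\le T$, put
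$$k_t=\sum_{j\le t}\ell_{i_j},\qquad\Pi_t=\prod_{j\le t}X_{i_j},\qquad F_t=\sum_{j\le t}Y_{i_j}\Pi_{j-1},$$
and let $F=F_T$. Then $F_t(x)=0.a_1\dots a_{k_t}$. Let $\mathcal T$ be given by Proposition B.

**Lemma 2.** *For every $v\in\mathcal T$ we have $|\partial_vF|\le b^{-Nn/2}$.*

*Proof.* Let $f$ be the minimal polynomial of $\xi$ over $\mathbf Z$. Write
$$G=f(F)=\sum_{|\mu|\le d}G_\mu(X)\,Y^\mu .$$
The sum has at most $(s+1)^d$ terms. We have $|G(x)|\ll b^{-Nn}$ and $|f'(F(x))|\gg1$.

Let $\mathcal A_j$ be the set of values at $x$ of the polynomials in $X$ alone which have size at most $jN^4$ and all of whose monomials have weight in $[0,n)$. Then $|\mathcal A_0|=3$, while
$$\log|\mathcal A_{N^2}|\le(3N^6)^{s+1}<2^{N^2}.$$
Hence $|\mathcal A_{j+1}|\le|\mathcal A_j|^2$ for some $j<N^2$. Fix such a $j$, and choose one polynomial representing each element of $\mathcal A_j$.

Put $J=2(d+1)(s+1)^d+1$. Consider the $|\mathcal A_j|^J$ sums
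$$A=\sum_{i=0}^{J-1}X_1^{2i}A_i,$$
where the $A_i$ are chosen representatives. For each $\mu$ and each integer $u$ with $N-d-1\le u<N$, take the part of $AG_\mu$ of weight in $[un,(u+1)n)$ and divide it by $X_1^u$. The result has size at most $(j+1)N^4$, so its value at $x$ lies in $\mathcal A_{j+1}$. The list of all these values has at most $|\mathcal A_j|^{J-1}$ possibilities.

Two of the sums therefore give the same list. From now on, $A=\sum X_1^{2i}A_i$ denotes their difference. The numbers $b^nA_i(x)$ are integers of absolute value less than $b^{2n}$, and they are not all zero. By (3), $A(x)\ne0$. Hence $|A(x)|\ge b^{-2Jn}$.

The polynomials $A$ and $AG$ have size at most $B$. Write $AG=Q+Q'+Q''$, where $Q$ collects the monomials of weight less than $(N-d-1)n$, and $Q''$ those of weight at least $Nn$. By the choice of $A$, we have $Q'(x)=0$. Thus
$$|Q(x)|\le|A(x)G(x)|+|Q''(x)|\ll e^Bb^{-Nn}.$$
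But $Q(x)\in b^{-(N-1)n}\mathbf Z$ and $n\ge B^6$, so $Q(x)=0$. Proposition B(b) now gives $\partial_vQ=0$. Consequently
$$A(x)f'(F(x))\,\partial_vF=\partial_v(Q'+Q'')-G(x)\,\partial_vA .$$
By Proposition B(a), the right side is $\ll sBe^B\,b^{(H-1)n}\,b^{-(N-d-1)n}$. Hence
$$|\partial_vF|\le b^{(H+2J+d+1-N)n}\le b^{-Nn/2},$$
because $N\ge Cr^d$. $\square$

*Proof of Theorem 4.* Let $v\in\mathcal T$, and put
$$\delta_t=\sum_{j\le t}v_{i_j},\qquad\omega_t=b^{k_t}\,\partial_vF_t .$$
Then $\partial_v\Pi_t=\delta_tb^{-k_t}$ and
$$\partial_vF_t=\sum_{j\le t}\big(v_{s+i_j}+\delta_{j-1}w_{i_j}\big)\,b^{-k_{j-1}} .$$
So $\omega_t$ is an integer. Write $\partial_vF_t$ as $\partial_vF$ minus the terms with $j>t$, and apply Lemma 2. For $k_t\le Nn/2$ we obtain
$$|\omega_t|,\ |\delta_t|\le1+T^2b^{(H-1)n}\le\tfrac12\,b^{Hn}. \tag{9}$$

Let $t,t',u,u'$ be the indices with $k_t=k$, $k_{t'}=k'$, $k_u=k+m$ and $k_{u'}=k'+m$. The polynomials $(F_u-F_t)/\Pi_t$ and $(F_{u'}-F_{t'})/\Pi_{t'}$ take the same value $\theta=0.a_{k'+1}\dots a_{k'+m}$ at $x$. Their difference is a relation of size at most $B$ and of degree at most one in $Y$. By Proposition B(b), they have the same derivative along $v$:
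$$b^{-m}\omega_u-\omega_t-\delta_t\theta=b^{-m}\omega_{u'}-\omega_{t'}-\delta_{t'}\theta .$$
Put $\Omega=\omega_{t'}-\omega_t$ and $\eta=\delta_{t'}-\delta_t$. These are integers, and $|\eta|\le b^{Hn}$. From (9) and $|\xi_{k'}-\theta|\le b^{-m}$ we get
$$|\Omega+\eta\,\xi_{k'}|\le2b^{Hn-m}\le b^{-3Hn}. \tag{10}$$
Put $\Pi=\Pi_{t'}/\Pi_t$.

*Case* (I). Here (10) forces $\eta=0$. So the function $\phi=\Pi$ satisfies $\partial_v\phi=0$. If we had $k'-k\le Hn$, then (8) would make $k'$ nearly rational. Hence the denominator $b^{k'-k}$ of $\phi(x)$ exceeds $b^n$.

*Case* (II). By (8) and (10), $|\Omega+\eta\rho|<b^{-Hn}$. So $\Omega+\eta\rho=0$. Put
$$\phi=\frac{F_{t'}-\Pi F_t}{1-\Pi}.$$
Then $\phi(x)=F_t(x)+b^{-k}\rho$. Differentiating the identity $(1-\Pi)\phi=F_{t'}-\Pi F_t$, we find
$$(1-\Pi(x))\,\partial_v\phi=b^{-k'}(\Omega+\eta\rho)=0 .$$
By (8), $|\xi-\phi(x)|\le b^{-m}$. Since $\xi$ is irrational, Liouville's inequality shows that the denominator of $\phi(x)$ is $\gg b^{m/d}$. So it exceeds $b^n$.

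In both cases $\phi$ does not depend on $v$, and $\partial_v\phi=0$ for all $v\in\mathcal T$. Proposition B(c) gives $\nabla\phi\in\mathcal N(B^5)$. Proposition A then gives $n\log b\le N^{35c_0s}$. As $s\le10r$, the theorem follows. $\square$

## 5. Proofs of Theorems 1 to 3

The next lemma uses the construction of block trees from data compression; see Kociumaka, Navarro and Prezza [14].

**Lemma 3.** *Let $N=2^J$ and*
$$r=2+8\sum_{j=1}^{J}\Big(1+\frac{2\,p(2^{j+1}n,Nn)}{2^jn}\Big).$$
*The word $W=a_1\dots a_{Nn}$ is a product of at most $N^2r$ words of length at most $n$, of which at most $r$ are distinct.*

*Proof.* Let $1\le j\le J$ and $\ell=2^jn$. Consider the integers $i\ge0$ such that $[i\ell,(i+1)\ell)$ contains a position $k<Nn$ which is new for the length $\ell$. Let $g_j$ be their number. For $i\ge1$, the positions in $(k-\ell,k]$ are new for the length $2\ell$, and each position arises in this way from at most two values of $i$. Hence
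$$g_j\le1+2p(2\ell,Nn)/\ell .$$

To each such $i$ attach the *covering word* $a_{i\ell+1}\dots a_{\min((i+2)\ell,Nn)}$. Every factor of $W$ of length at most $\ell$ occurs in a covering word: extend it to a factor of $W$ of length $\ell$, and take the first occurrence of the latter.

For $j=J,J-1,\dots,0$ we construct a list $\mathcal F_j$ of factors of $W$ of length at most $2^jn$. Each factor carries marked positions, among them its two ends. The list $\mathcal F_J$ consists of $W$ with two marks. Given $\mathcal F_j$, place each of its members inside a covering word and transfer its marks. Then cut each covering word into at most four pieces of length at most $2^{j-1}n$, and mark their ends. These pieces form $\mathcal F_{j-1}$. The total number of marks increases by at most $8g_j$, so $\mathcal F_0$ has at most $r$ marks.

Cutting the members of $\mathcal F_0$ at their marks gives at most $r$ words of length at most $n$. By induction on $j$, each member of $\mathcal F_j$ is a product of at most $4^jr$ of these words, with a cut at each of its marks. The case $j=J$ is the lemma. $\square$

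*Proof of Theorem 1.* Let $N=2^J$ be the largest power of $2$ with $3N\le(\log n)^{d+2}$. Put
$$K=\max\Big(1,\ \max_{0\le j\le J+1}\frac{p(2^jn,Nn)}{2^jn}\Big).$$
All blocks counted here lie among the first $3Nn$ digits. So it is enough to prove that $K\gg\log n/(\log\log n)^2$. We may assume $K\le\log n/(\log\log n)^2$.

Put $r=\lfloor42JK\rfloor$, so that $r\ll\log n/\log\log n$. For large $n$ we have $N\ge Cr^d$, and Lemma 3 gives condition (i) of Theorem 4. Choose $j$ with $Cr\le2^j<2Cr$. Since $\sqrt N\gg(\log n)^2$, we get for large $n$
$$p(Crn,Nn)\le p(2^jn,Nn)\le2CrKn\le\sqrt N\,n .$$
So condition (ii) holds too. Theorem 4 gives
$$\log n\le Cr\log N\ll K(\log\log n)^2. \qquad\square$$

*Proof of Theorem 2.* Put $K=p(n)/n\ge1$. We may assume $K\le\sqrt{\log n}$. Choose $m$ with $n/2\le m<n$ and $p(m+1)-p(m)\le3K$.

We use the Rauzy graph, as in [6, 10]. Its vertices are the blocks of length $m$ and its edges are the blocks of length $m+1$. The expansion of $\xi$ describes a path through all its edges. Mark the initial vertex and every vertex of in-degree or out-degree at least two. There are at most $8K$ marked vertices, and they divide the edges into at most $11K$ unbranched paths. After marking at most $9K$ further vertices, we have at most $20K$ marked vertices and at most $20K$ paths, each of length at most $n/8$.

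Call a position a *cut* if its block of length $m$ is marked. Consecutive cuts are at most $n/8$ apart, and at most $20K$ distinct words occur between them.

Let $V,V'$ be marked vertices, with $V$ occurring among the first $n^2$ digits. Suppose that $V'$ occurs at distance $\Delta$ after an occurrence of $V$, and also at distance $\Delta'$, where $0\le\Delta<\Delta'\le n/4$. Then the suffix of $V$ of length $m-\Delta\ge n/4$ has period $\Delta'-\Delta$. By hypothesis, $\Delta'-\Delta>n/\log n$. So, for a given $V$, there are at most $\Gamma=\lceil20K\log n\rceil$ possible pairs $(V',\Delta)$ with $\Delta\le n/4$. In particular, within the first $n^2$ digits, an interval of length $n/4$ starting at a cut contains at most $\Gamma$ cuts.

Put $r=\lfloor20K\rfloor+1$, $h=Cr$ and $N=\Gamma^{16h+4}$. Then $N\ge Cr^d$ and $\log N\ll K\log\log n$. For large $n$, all the digits used below are therefore among the first $n^2$. The cuts divide $a_1\dots a_{Nn}$ into at most $(8N+1)\Gamma\le N^3$ words. At most $r$ of them are distinct, the last one included. So condition (i) holds.

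Now consider a block of length $hn$ at a position $k<Nn$. Let $k_0$ be the last cut not exceeding $k$, and let $k_{i+1}$ be the last cut not exceeding $k_i+n/4$. Then $k_{i+1}-k_i>n/8$. The block is determined by $k-k_0$, by the vertex at $k_0$, and by the next $8h+1$ pairs formed of a vertex and a distance. Hence
$$p(hn,Nn)\le n\,\Gamma^{8h+2}=\sqrt N\,n,$$
which is condition (ii). Theorem 4 gives $\log n\le Cr\log N\ll K^2\log\log n$. $\square$

*Proof of Theorem 3.* Put $h=2C(r+1)$ and $N=(r+1)^{2h+2}$. Suppose first that $n\ge2N+h$. A block of length $hn$ at a position less than $2Nn$ is determined by an offset less than $2n$ and by $h+1$ consecutive words of the factorization. So $p(hn,2Nn)\le2n\,r^{h+1}$. Theorem 4, with $2n$ and $r+1$ in place of $n$ and $r$, gives $2n\le N^{C(r+1)}$. In this case, and also if $n<2N+h$, we obtain $\log n\ll r^2\log(r+1)$. The theorem follows. $\square$

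## 6. Concluding remarks

The natural aim of this method is the bound $p(n)\gg n\log n$ for every large $n$. We have not proved it. In Theorem 1, one factor $\log\log n$ is lost in Lemma 3, and the other comes from the degrees of the relations in Proposition A.

The hypothesis of Theorem 2 is needed because $p(n)$ does not record the lengths of periodic stretches longer than $n$. Each new length may require a new variable, so we cannot bound the parameter $r$ of Theorem 4 in terms of $p(n)$ alone. For this reason, Theorems 1 and 2 do not contain the statement (1) for all $n$.

Finally, the bound in Proposition A must be exponential in the number of variables, as the relations $X_{i+1}=X_i^2$ show. The argument as it stands therefore cannot go beyond the order $n\log n$.
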